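# Hybrid sub-Weyl bounds for Hecke $L$-functions

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

The purpose of this article is to pass below the exponent $\frac13$ for Hecke $L$-functions of the full modular group, in ranges where the spectral parameter or weight $K$ of the cusp form may account for most of the conductor. For every $\eta>0$ we find $\delta>0$ such that

$$L(\tfrac12+it,f)\ll t^{1/3-\delta},\qquad K^{9/7+\eta}\le t\le K^{5/2},\tag{1.1}$$

$$L(\tfrac12,f\otimes\chi)\ll (qK)^{1/3-\delta},\qquad K^{2/7+\eta}\le q\le K^{1/2-\eta},\tag{1.2}$$

where $\chi$ is any non-principal character to a prime modulus $q$. Among the roughly $K_0^2$ forms with $K\le K_0$, at most $O(\log\log K_0)$ have to be left out. The excluded set is independent of $t$ and $\chi$.

We first fix the notation. Throughout, $f$ is a Hecke eigen cusp form for $\mathrm{PSL}_2(\mathbb Z)$. If $f$ is real analytic, we write its Laplace eigenvalue as $\frac14+K^2$ with $K>0$, and put $\sigma=1$. If $f$ is holomorphic of weight $2k$, we put $K=k-\frac12$ and $\sigma=-1$. The normalised Hecke eigenvalues $\lambda=\lambda_f$ are real, and

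$$\lambda(m)\lambda(n)=\sum_{d\mid(m,n)}\lambda(mn/d^2).\tag{1.3}$$

The function $L(s,f\otimes\chi)$ is the continuation of $\sum\lambda_f(n)\chi(n)n^{-s}$. At $s=\frac12+it$ the convexity bound is $(q(K+|t|))^{1/2+\varepsilon}$, and the same bound with exponent $\frac13$ is named after Weyl.

The Weyl bound was obtained by Good [8] in the $t$-aspect for a fixed holomorphic form, and by Ivić [13] in the spectral aspect at $t=0$. Jutila and Motohashi [16] proved the uniform estimate

$$L(\tfrac12+it,f)\ll(K+|t|)^{1/3+\varepsilon}.\tag{1.4}$$

For $t\ge K^{3/2}$ it follows from a spectral mean square. For smaller $t$, even a spectral interval of unit length contains too many forms, and they needed a fourth moment. For real $\chi$, Young [23] extended the work of Conrey and Iwaniec [6] to

$$L(\tfrac12,f\otimes\chi)\ll(qK)^{1/3+\varepsilon}.\tag{1.5}$$

For complex $\chi$, hybrid bounds such as those of [1] and [22] do not reach this exponent. For a fixed form, Holowinsky, Munshi, Sharma and Streipel [11] have announced the exponent $\frac13-\frac1{174}$ in the $t$-aspect. We do not use their result.

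Call $f$ *$B$-regular* if $L(s,\mathrm{sym}^2f)$ has no zero in the disc $|s-1|\le B/\log K$.

**Theorem 1.** *For every $\varepsilon>0$ there is a $B$ such that all $B$-regular forms satisfy*

$$L(\tfrac12+it,f)\ll_\varepsilon\left(K^{3/28}t^{1/4}+t^{49/148}\right)t^\varepsilon,\qquad K^{9/7}\le t\le K^{5/2}.$$

**Theorem 2.** *For every $\varepsilon>0$ there is a $B$ such that all $B$-regular forms satisfy*

$$L(\tfrac12,f\otimes\chi)\ll_\varepsilon\left(K^{5/14}q^{1/4}+K^{13/40}q^{7/20}\right)K^\varepsilon$$

*for every prime $q$ with $K^{2/7}\le q\le K^{1/2}$ and every non-principal $\chi$ modulo $q$.*

Since $\frac{49}{148}=\frac13-\frac1{444}$, Theorem 1 improves (1.4) well inside the difficult range $t\le K^{3/2}$. The bound of Theorem 2 equals (1.5) at the two ends of its range and is smaller in between. At $q=K^{9/28}$ it is $(qK)^{49/148+\varepsilon}$.

A log-free zero density estimate makes these statements unconditional outside a very thin set.

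**Theorem 3.** *For each $B$, at most $O_B(\log\log K_0)$ forms with $K\le K_0$ fail to be $B$-regular. Hence (1.1) and (1.2) hold for all but $O_\eta(\log\log K_0)$ of the forms with $K\le K_0$.*

We have not been able to remove the exceptional set. Nor do we improve (1.4) at the untwisted central point.

The proof starts from the amplified second moment, which goes back to Iwaniec [14] in the spectral aspect and to Bykovskiĭ [5] for twists. The need for a lower bound for short sums of Hecke eigenvalues already appears in [14], and it is our only use of regularity. The off-diagonal terms have the shape

$$\sum_\ell\sum_m\alpha_\ell\,\beta_m\,\gamma_{m+Q\ell}\,e(\phi(\ell,m)),\qquad e(x)=e^{2\pi ix},\tag{1.6}$$

where the short variable $\ell$ comes from the amplifier. We treat all three coefficient sequences as arbitrary. As a bilinear form in $\beta$ and $\gamma$, the sum (1.6) has a band matrix $T$. If the sum is large, then many small blocks of $T$ have large norm, and the trace of $(TT^*)^3$ shows that this cannot happen.

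Bounding a singular value by the cubic trace of a Gram matrix is an idea used by Guth and Maynard [10] for Dirichlet polynomials. Here the trace leads to spacing problems in the manner of Bombieri and Iwaniec [2].

**Convention.** The parameter $K$ is large and $\eta>0$ is small and fixed. The number $\varepsilon>0$ is arbitrarily small and may change from line to line. Implied constants may depend on $\eta$ and $\varepsilon$. A quantity is *negligible* if it is $O_A(K^{-A})$ for every $A$. A smooth function is *flat* if it remains $O(K^\varepsilon)$ after any fixed number of applications of the operators $x\partial_x$, where $x$ runs over its variables.

We use stationary phase in the following standard form ([12, §7.7], [18]). Consider an $n$-fold integral with a flat amplitude of bounded support. Suppose its phase is $Y$ times a function with bounded derivatives, Hessian determinant $\gg1$ in absolute value, and at most one critical point. Suppose also that $Y$ exceeds a fixed positive power of $K$. Then, up to a negligible error, the integral is $Y^{-n/2}e^{i\varphi_*}$ times a flat function of the parameters, where $\varphi_*$ is the critical value.

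## 2. Basic identities

The first lemma puts the sum formulas of Kuznetsov and Petersson into a common form.

**Lemma 1.** *Let $K^\eta\le G\le K^{1-\eta}$. There is a positive measure $\mu$ on the real sequences satisfying (1.3), with $\mu(\{\lambda_f\})\gg K^{-\varepsilon}$, such that*

$$\int\lambda(m)\lambda(n)\,d\mu=\Delta\,\delta_{m,n}+\sum_{c\ge1}\frac{S(m,n;c)}c\,\widehat h\Big(\frac{4\pi\sqrt{mn}}c\Big),\qquad\Delta\ll KG.\tag{2.1}$$

*For $x\le KG^{1-\varepsilon}$ the quantity $\widehat h(x)/x$ is negligible. For $10K\le x\le K^{10}$ we have, up to a negligible error,*

$$\widehat h(x)=\frac{KG}{\sqrt x}\sum_\pm W_\pm(x)e^{\pm i\omega(x)},\qquad x\omega'(x)=\Omega(x):=\sqrt{x^2+4\sigma K^2},\tag{2.2}$$

*with flat functions $W_\pm$.*

*Proof.* If $\sigma=1$, apply Kuznetsov's formula [16, Lemma 1] with

$$h(r)=K^{-2}(r^2+\tfrac14)\sum_\pm\exp\left(-((r\pm K)/G)^2\right),$$

and include the continuous spectrum in $\mu$. If $\sigma=-1$, sum Petersson's formula [16, Lemma 2] over the weights $2k'$ against $h_1((k'-k)/G)$, where $h_1\ge0$ is a fixed bump function with $h_1(0)=1$. The mass of $f$ is $\gg L(1,\mathrm{sym}^2f)^{-1}\gg K^{-\varepsilon}$.

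For $x\le K^{-A}$ we have $\widehat h(x)\ll x^2$, by [16, (3.10)] and the power series of $J_{2k'-1}$ respectively. For larger $x$ we have, up to a negligible error,

$$\widehat h(x)=KG\sum_\pm\int g_\pm(Gu)\,e^{\pm i(x\,\mathrm c(u)-2Ku)}\,du.$$

Here $\mathrm c=\cosh$ if $\sigma=1$ and $\mathrm c=\cos$ if $\sigma=-1$, and the $g_\pm$ lie in a bounded set of Schwartz functions. The first case is [16, (3.15)]. The second follows from the Bessel integral [16, (3.35)] by Poisson summation in $k'$.

If $x\le KG^{1-\varepsilon}$, the phase has derivative $\asymp K$ on the effective range of $u$, so the integral is negligible. Otherwise put $u=v/G$, extract the factor $e^{\pm ix}$, and apply stationary phase with $Y=x/G^2$. The critical value $\omega$ satisfies $\omega'(x)=\mathrm c(u_0)$, where $x\,\mathrm c'(u_0)=2K$. This gives (2.2). ∎

Now let either $q=1$ and $\chi=1$, or $q$ be prime and $\chi$ non-principal. For a smooth $V$ supported in $[1,2]$ with bounded derivatives, put

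$$S(\lambda)=N^{-1/2}\sum_n\lambda(n)\chi(n)n^{-it}V(n/N).\tag{2.3}$$

**Lemma 2.** *If $(\ell,q)=1$, then*

$$\int\lambda(\ell)|S(\lambda)|^2d\mu=O\Big(KG\frac{d(\ell)}{\sqrt\ell}\Big)+\frac Nq\sum_{c\ge1}\frac1c\sum_{\substack{a,b\in\mathbb Z\\ c\mid ab-q^2\ell}}\Xi\cdot I,\tag{2.4}$$

*where*

$$I=\iint V(y_1)\overline{V(y_2)}\Big(\frac{y_2}{y_1}\Big)^{it}\widehat h\Big(\frac{4\pi N\sqrt{\ell y_1y_2}}c\Big)e\Big(\frac{N(ay_1+by_2)}{cq}\Big)dy_1dy_2.$$

*If $(c,q)=1$, then $\Xi=\bar\chi(a)\chi(-b)$. Otherwise $|\Xi|\le q$, and $\Xi=0$ unless $q$ divides both $a$ and $b$.*

*Proof.* Sorting the residues $b_0$ by $d=(b_0,c)$ gives the well-known identity

$$\sum_{\substack{a_0,b_0\bmod c\\a_0b_0\equiv\ell}}e\Big(\frac{a_0n_1+b_0n_2}c\Big)=\sum_{d\mid(\ell,n_1,c)}d\,S\Big(\frac{\ell n_1}{d^2},n_2;\frac cd\Big).\tag{2.5}$$

Expand $|S|^2$ as a sum over $n_1,n_2$, apply (1.3) to $\lambda(\ell)\lambda(n_1)$, and use (2.1). The diagonal terms have $n_1=dn$ and $n_2=\ell n/d$ with $d\mid\ell$. Thus $n\le2N/\sqrt\ell$, which gives the first term of (2.4). The Kloosterman sums combine into the left side of (2.5), multiplied by $c^{-1}\widehat h(4\pi\sqrt{\ell n_1n_2}/c)$.

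Insert

$$\chi(n_1)\bar\chi(n_2)=\frac1q\sum_{r_1,r_2\bmod q}\bar\chi(r_1)\chi(-r_2)\,e\Big(\frac{r_1n_1+r_2n_2}q\Big)$$

and apply Poisson summation in $n_1$ and $n_2$. We obtain (2.4), with $\Xi$ the sum of $\bar\chi(r_1)\chi(-r_2)$ over those $r_1,r_2$ for which

$$a=a_0q+r_1c,\qquad b=b_0q+r_2c,\qquad a_0b_0\equiv\ell\pmod c$$

with integers $a_0,b_0$.

If $(c,q)=1$, then $r_1\equiv a\bar c$ and $r_2\equiv b\bar c$ modulo $q$, which gives the stated value. If $q$ is prime and $c=qc_1$, then $q$ divides $a$ and $b$. Put $d_1=(ab/q^2-\ell)/c_1$, which must be an integer. The congruence becomes

$$r_2(r_1c_1-a/q)\equiv r_1b/q-d_1\pmod q.$$

The coefficient of $r_2$ and the right side cannot both vanish modulo $q$, because $q\nmid\ell$. Hence each $r_1$ admits at most one $r_2$. ∎

## 3. Basic inequalities

We deal first with the amplifier.

**Lemma 3.** *There is a $B=B(\eta)$ such that every $B$-regular form satisfies*

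$$\sum_{l\le D}|\lambda_f(l)|\gg DK^{-2\eta},\qquad1\le D\le K.$$

*Proof.* Put $P=K^{\eta/2}$, and fix a smooth $W\ge0$ supported in $[1,2]$ with integral $1$. The explicit formula for $L(s,\mathrm{sym}^2f)$ gives

$$\sum_p(\lambda_f(p)^2-1)\frac{\log p}pW\Big(\frac{\log p}{\log P}\Big)=-\log P\sum_\rho\int W(u)P^{(\rho-1)u}du+O(1),\tag{3.1}$$

where $\rho$ runs over all zeros. The higher prime powers have been estimated by the Kim–Sarnak bound [17].

Each integral is $O((|\rho-1|\log P)^{-2})$. The trivial zeros contribute $O(1)$ to $\sum|\rho-1|^{-2}$. The number of non-trivial zeros with $|\rho-1|\le r$ is $O(1+r\log(K+r))$; see [21, §3] and [15, Proposition 5.7]. For a $B$-regular form with $B\ge1$, it follows that

$$\sum_\rho|\rho-1|^{-2}\ll B^{-1}\log^2K+\log K.$$

If $B$ is large in terms of $\eta$, then (3.1) is at most $\frac12\log P$ in absolute value. Hence $\sum_{P\le p\le P^2}\lambda_f(p)^2/p\gg1$.

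The lift $\mathrm{sym}^2f$ is cuspidal on $\mathrm{GL}_3$ by [7]. So [21, (2.6)] gives

$$\sum_p\lambda_f(p^2)^2(\log p)\,p^{-1-1/\log K}\ll\log K.$$

Thus $\sum_{P\le p\le P^2}\lambda_f(p)^4/p\ll1$, and Hölder's inequality yields $\sum_{P\le p\le P^2}|\lambda_f(p)|/p\gg1$. Consequently, for some $P_1\in[P,P^2]$,

$$\sum_{P_1/2<p\le P_1}|\lambda_f(p)|\gg P_1/\log P_1.$$

Each single term is $O(P_1^{1/2})$. Let $j=\lfloor\log D/\log P_1\rfloor\le2/\eta$. The products of $j$ distinct primes from this interval contribute $\gg(P_1/\log P_1)^j\gg DK^{-2\eta}$ to the sum in the lemma. ∎

*Proof of the first assertion of Theorem 3.* The map $f\mapsto\mathrm{sym}^2f$ is injective at level one [19], and $\mathrm{sym}^2f$ has analytic conductor $O(K^2)$. We use the log-free estimate of Brumley, Thorner and Zaman [4], which is unconditional on $\mathrm{GL}_3$. It states that the cuspidal $L$-functions of analytic conductor at most $R$ have altogether $O(R^{c(1-\beta)})$ zeros in the rectangle $\Re s\ge\beta$, $|\Im s|\le1$. Here $\frac12\le\beta\le1$ and $c$ is absolute.

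Hence only $e^{O(B)}$ forms with $K_1\le K\le K_1^2$ are not $B$-regular, once $K_1$ is large. Apart from a bounded initial range, $O(\log\log K_0)$ such ranges cover all $K\le K_0$. ∎

The second assertion of Theorem 3 then follows from Theorems 1 and 2. We turn to the two spacing lemmas.

**Lemma 4.** *Let $H,\nu\ge1$, and let $|g''|\asymp U$ on an interval of length $H$. The number of sextuples of integers in this interval with*

$$\sum_{i=1}^6(-1)^i\ell_i=0,\qquad\Big|\sum_{i=1}^6(-1)^ig(\ell_i)\Big|\le\nu U$$

*is $O(\nu H^{3+\varepsilon})$.*

*Proof.* After an affine change of variables, the points $(\ell,g(\ell))$ are $H^{-1}$-separated on a curve of length and curvature $\asymp1$. The discrete restriction theorem of Bourgain and Demeter [3, Theorem 2.2], which is uniform over such curves (see also [9]), gives

$$\int_0^1\!\!\int_{-1}^1\Big|\sum_\ell e\big(x\ell+y\,g(\ell)/U\big)\Big|^6dy\,dx\ll H^{3+\varepsilon}.$$

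By the positivity of Fejér's kernel, the number in question is at most $O(\nu)$ times the part of this integral with $|y|\le1/(2\nu)$. ∎

For small $\tau a$, write

$$\langle a\rangle_\tau=\frac2\tau\left(1-(1+\tau a)^{-1/2}\right)=a\left(1-\tfrac34\tau a+\cdots\right).$$

The next lemma resembles the spacing theorem of Robert and Sargos [20]. The average over $\tau$ makes it elementary.

**Lemma 5.** *Let $\tau,\tau'$ be real random variables, not necessarily independent. Suppose that $|\tau|\asymp\tau_0$ and $|\tau'|\asymp\tau_0'$, that their densities are $O(1/\tau_0)$ and $O(1/\tau_0')$, and that $\tau_0H$ and $\tau_0'H$ are sufficiently small. For $1\le\nu\ll H^2$, the expected number of integer solutions of*

$$\left|\langle a_1\rangle_\tau\langle a_2\rangle_{\tau'}-\langle a_3\rangle_\tau\langle a_4\rangle_{\tau'}\right|\le\nu,\qquad|a_i|\le H,\tag{3.2}$$

*is $O(\nu H^{2+\varepsilon})$.*

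*Proof.* For $1\le A\le H$ and $\delta>0$, let $E(A)$ count the integers $b_1,\dots,b_4\in[A,2A]$ for which

$$\Gamma(\tau)=\log\frac{\langle b_1\rangle_\tau\langle b_2\rangle_\tau}{\langle b_3\rangle_\tau\langle b_4\rangle_\tau}$$

satisfies $|\Gamma(\tau)|\le\delta$. We claim that

$$\mathbb E\,E(A)\ll A^{2+\varepsilon}(1+\delta A^2).\tag{3.3}$$

Put $e_1=b_1+b_2-b_3-b_4$ and $e_2=b_1b_2-b_3b_4$. The function $\log(\langle b_1\rangle_\tau\langle b_2\rangle_\tau/b_1b_2)$ is symmetric, so it is a convergent power series in $\tau(b_1+b_2)$ and $\tau^2b_1b_2$. Therefore both $\Gamma(\tau)-\log(b_1b_2/b_3b_4)$ and $\tau\Gamma'(\tau)$ are equal to

$$-\tfrac34\tau e_1+O\big(\tau^2(A|e_1|+|e_2|)\big).$$

Since $|\log(b_1b_2/b_3b_4)|\asymp|e_2|/A^2$, a quadruple can be counted only if $e_2\ll A^2(\delta+\tau_0|e_1|)$. If in addition $\tau_0|e_1|\ge\delta$, then $|\Gamma'|\asymp|e_1|$, and the quadruple is counted with probability $O(\delta/\tau_0|e_1|)$.

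We have $(b_3-b_1)(b_4-b_1)=b_1e_1-e_2$. By the divisor bound, each pair $(e_1,e_2)\ne(0,0)$ comes from $O(A^{1+\varepsilon})$ quadruples. The pair $(0,0)$ comes from $O(A^2)$. Hence

$$\mathbb E\,E(A)\ll A^2+A^{1+\varepsilon}\sum_{|e_1|\le2A}\big(1+A^2(\delta+\tau_0|e_1|)\big)\min\Big(1,\frac\delta{\tau_0|e_1|}\Big),$$

which proves (3.3). The same bound holds with $\tau'$ in place of $\tau$, and for negative $b_i$.

The solutions of (3.2) with $|a_1a_2|\le10\nu$ also have $a_3a_4\ll\nu$. There are $O((H+\nu)^2H^\varepsilon)$ of these, which is acceptable.

For the others, fix the signs and the dyadic sizes $A_i$ of the $a_i$. Then $A_1A_2\asymp A_3A_4$, and the logarithm of the ratio of the two products in (3.2) is $O(\delta)$, where $\delta=\nu/(A_1A_2)$. Detect this condition with Fejér's kernel, and apply Hölder's inequality to the four exponential sums and then to the expectation. By (3.3), the expected number of solutions is

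$$\ll H^\varepsilon\prod_{i=1}^4\big(A_i^2(1+\delta A_i^2)\big)^{1/4}.$$

Finally,

$$A_1^2A_2^2(1+\delta A_1^2)(1+\delta A_2^2)=A_1A_2(A_2+\nu A_1)(A_1+\nu A_2)\ll\nu^2H^4,$$

and likewise for $A_3,A_4$. ∎

We can now estimate (1.6). In the next lemma $c_0>0$ is a sufficiently small absolute constant.

**Lemma 6.** *Let $\phi(\ell,m)$ be real and smooth on $[\Lambda/2,3\Lambda]\times[M/2,3M]$, let $Q\ne0$ be an integer, and let $C>0$. Assume one of the following.*

*(I) We have $Q=1$, $\Lambda\le c_0M$ and*
$$2\pi\,\partial_m\phi=\pm C\ell^{1/2}m^{-3/2}(1+E),\qquad|\ell^im^j\partial_\ell^i\partial_m^jE|\le c_0\quad(i+j\le4).$$

*(II) We have $M\le c_0|Q|\Lambda$ and*
$$2\pi\,\partial_m\phi=\pm C\,|Qm(m+Q\ell)|^{-1/2}.$$

*Put $U=C(\Lambda M)^{-3/2}$. Let $H\ge1$ and $\theta=H/\Lambda+|Q|H/M$ satisfy*

$$UH^6\ll M,\qquad H^2\ll UM,\qquad H^2\Lambda\ll M,\qquad\theta(1+UH^2)\le c_0.\tag{3.4}$$

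*Then, for all coefficients of modulus at most $1$,*

$$\mathcal B:=\sum_{\Lambda\le\ell<2\Lambda}\ \sum_{M\le m<2M}\alpha_\ell\beta_m\gamma_{m+Q\ell}\,e(\phi(\ell,m))\ll\Lambda MH^{-1/3+\varepsilon}.$$

*Proof.* Put $\Psi(m,n)=\phi((n-m)/Q,m)$. Divide the range of $\ell$ into $O(\Lambda/H)$ intervals $\mathcal I$ of length at most $H$. Let $T_{\mathcal I}$ be the matrix with entry $\alpha_\ell e(\Psi(m,n))$ when $M\le m<2M$ and $n=m+Q\ell$ with $\ell\in\mathcal I$, and with entry $0$ otherwise.

Divide the rows into sets $\mathcal M$, each consisting of at most $H$ consecutive terms of a progression modulo $Q$. Since $|Q|H\le M$, we need only $O(M/H)$ sets. The submatrix $T_{\mathcal I,\mathcal M}$ has $O(H)$ non-zero columns, so it contributes $O(H\|T_{\mathcal I,\mathcal M}\|)$ to $\mathcal B$.

The matrices $T_{\mathcal I,\mathcal M}T_{\mathcal I,\mathcal M}^*$ are the diagonal blocks of $T_{\mathcal I}T_{\mathcal I}^*$. Their top unit eigenvectors $v_{\mathcal M}$ are orthonormal, so Jensen's inequality gives

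$$\sum_{\mathcal M}\|T_{\mathcal I,\mathcal M}\|^6=\sum_{\mathcal M}\langle T_{\mathcal I}T_{\mathcal I}^*v_{\mathcal M},v_{\mathcal M}\rangle^3\le\operatorname{tr}(T_{\mathcal I}T_{\mathcal I}^*)^3.$$

Let $\mathcal T$ be the sum of these traces over $\mathcal I$. By Hölder's inequality, $\mathcal B\ll H(\Lambda MH^{-2})^{5/6}\mathcal T^{1/6}$. It therefore suffices to prove

$$\mathcal T\ll\Lambda MH^{2+\varepsilon}.\tag{3.5}$$

Expand the traces. A term is indexed by $m_1=m$ and by a sextuple $\ell_1,\dots,\ell_6$ from one interval $\mathcal I$ with $\sum(-1)^i\ell_i=0$. The other rows and the columns are determined by

$$n_1=m_1+Q\ell_1=m_2+Q\ell_2,\quad n_2=m_2+Q\ell_3=m_3+Q\ell_4,\quad n_3=m_3+Q\ell_5=m_1+Q\ell_6.$$

There are $O(\Lambda H^4)$ sextuples in all. For a fixed sextuple the product of the $\alpha$'s is constant, and $m$ runs over an interval. Thus $\mathcal T$ is at most the sum over the sextuples of $|\sum_me(\Theta(m))|$, where

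$$\Theta(m)=\Psi(m_1,n_1)-\Psi(m_2,n_1)+\Psi(m_2,n_2)-\Psi(m_3,n_2)+\Psi(m_3,n_3)-\Psi(m_1,n_3).$$

All the $m_i$ and $n_i$ move together with $m$. Writing $\partial=\partial_m+\partial_n$ and $F=\partial_m\partial_n\partial\Psi$, we therefore have

$$\Theta'(m)=\int_{m_1}^{m_2}\!\!\int_{n_1}^{n_2}F+\int_{m_1}^{m_3}\!\!\int_{n_2}^{n_3}F.\tag{3.6}$$

The same formula with $\partial F$ in place of $F$ gives $\Theta''$.

In case (I), $8\pi F=\pm C(\ell m)^{-3/2}(1+E_1)$, where $E_1$ and its scaled derivatives of order at most two are $O(c_0)$. In case (II), $8\pi F=\pm C|Q|^{-1/2}|mn|^{-3/2}$. In both cases $Q^2|F|\asymp U$. The ratio $r=\partial F/F$ satisfies $-r\asymp1/M$ and varies by $O(\theta/M)$ on the two rectangles. Hence, for real $m\in[M,2M]$,

$$\Theta'\ll UH^2,\qquad\Theta''=r(m_1,n_2)\,\Theta'+O(\theta UH^2/M).\tag{3.7}$$

By the last condition in (3.4), we have $-\Theta''/\Theta'\asymp1/M$ wherever $|\Theta'|\ge\frac14$. The set where $|\Theta'|\ge\frac14$ is therefore an initial segment of $[M,2M]$, on which $|\Theta'|$ has a constant order of magnitude. Van der Corput's second derivative test bounds the sum over this segment by $O((MUH^2)^{1/2})$, which is $O(MH^{-2})$ by (3.4). Summed over the sextuples, this agrees with (3.5).

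On the rest of the range $|\Theta'|<\frac14$. Put $M_0=(M/UH^2)^{1/2}$, so that $1\ll M_0\ll M$ and $\Theta''\ll M_0^{-2}$. Divide $[M,2M]$ into intervals of length $\asymp M_0$. On each of them $\Theta$ is linear up to a function of bounded variation, and $1+M_0|\Theta'|$ has a constant order of magnitude. By partial summation and the formula for a geometric series, the remaining sum over $m$ is

$$\ll\int_M^{2M}\frac{dm}{1+M_0|\Theta'(m)|}.$$

By (3.4) we have $M_0U\gg1$. A dyadic decomposition of the values of $|\Theta'|$ now reduces (3.5) to the estimate

$$\int_M^{2M}\#\{\text{sextuples with }|\Theta'(m)|\le\nu U\}\,dm\ll\nu\Lambda MH^{2+\varepsilon},\qquad1\le\nu\ll H^2.\tag{3.8}$$

In case (I), put $g(\ell)=\partial_m\phi(\ell,m)$, so that $|g''|\asymp U$. Each $m_i$ occurs in two terms of $\Theta'$, with opposite signs. Since $\partial_\ell\partial_m^2\phi\ll U\Lambda/M$, replacing $m_i$ by $m$ while keeping the $\ell$'s fixed costs $O(H^2U\Lambda/M)=O(U)$. Thus $\Theta'(m)=-\sum(-1)^ig(\ell_i)+O(U)$. Lemma 4, applied for each $m$ and each $\mathcal I$, gives (3.8).

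In case (II), $\partial\Psi$ is a constant multiple of $|m|^{-1/2}|n|^{-1/2}$, so both integrals in (3.6) factor. Write

$$m_2=m+Qa_1,\quad n_1=n_2+Qa_2,\quad m_3=m+Qa_3,\quad n_3=n_2+Qa_4,\quad n_2=m+Q\ell_0.$$

The sextuple is determined by the integers $\ell_0\in[\Lambda/2,3\Lambda]$ and $a_1,\dots,a_4\in[-H,H]$. With $\tau=Q/m$ and $\tau'=Q/n_2$, formula (3.6) gives

$$|\Theta'(m)|\asymp U\left|\langle a_1\rangle_\tau\langle a_2\rangle_{\tau'}-\langle a_3\rangle_\tau\langle a_4\rangle_{\tau'}\right|.$$

Choose the real number $m$ and the integer $\ell_0$ independently and uniformly. Then $|n_2|\asymp|Q|\Lambda$, and $n_2$ has density $O(1/|Q|\Lambda)$ because $|Q|\le M$. Lemma 5 applies with $\tau_0=|Q|/M$ and $\tau_0'=1/\Lambda$, and it gives (3.8). ∎

## 4. Reduction

We treat Theorems 1 and 2 together, with the following choices.

- For Theorem 1: $q=1$, $C=t$, and $Z=\max(K,t^{28/37})$.
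- For Theorem 2: $t=0$, $C=qK$, and $Z=K$.

In both cases $C^{2/3}\le Z\le C^{7/9}$. Define $G$ and $D$ by

$$KG=ZC^{2\eta},\qquad D^2=\min\left(Z^{11/7}C^{-1},\,Z^{21/10}C^{-7/5}\right).\tag{4.1}$$

Then $1\le D\le C^{1/9}$, and $G$ is admissible in Lemma 1 because $Z\le K^{70/37}$.

The approximate functional equation [15, Theorem 5.3 and Proposition 5.4] and a smooth dyadic partition give

$$L(\tfrac12+it,f\otimes\chi)\ll C^\varepsilon(1+|S(\lambda_f)|)$$

for some sum (2.3) with $N\le C^{1+\eta}$. We fix this $N$ and $V$.

Our amplifier is $\mathcal A(\lambda)=\sum_{l\le D}\operatorname{sgn}(\lambda_f(l))\lambda(l)$. By (1.3),

$$\mathcal A(\lambda)^2=\sum_{\ell\le D^2}w(\ell)\lambda(\ell),\qquad|w(\ell)|\le d(\ell)D\ell^{-1/2}.$$

In the case of Theorem 2 we have $D\le K^{1/6}<q$, so $w$ is supported on integers prime to $q$. We shall prove that

$$\int\mathcal A(\lambda)^2|S(\lambda)|^2d\mu\ll KGD\,C^\varepsilon.\tag{4.2}$$

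Positivity and Lemma 3 then give, for $B(\eta)$-regular $f$,

$$L(\tfrac12+it,f\otimes\chi)\ll(Z/D)^{1/2}C^{O(\eta)}\ll\left(C^{1/4}Z^{3/28}+C^{7/20}Z^{-1/40}\right)C^{O(\eta)}.$$

The first term dominates when $Z\ge C^{28/37}$. As $\eta$ is arbitrary, both theorems follow.

Apply Lemma 2 to the left side of (4.2). The first term of (2.4) contributes $O(KGDC^\varepsilon)$. In the second, restrict $\ell$ to $[\Lambda,2\Lambda)$ and $c$ to a dyadic interval on which $N\sqrt\ell/c\asymp X$. By Lemma 1 and Weil's bound, the moduli with $X<ZC^\eta$ are negligible before Poisson summation is applied. We may thus assume

$$1\le\Lambda\le D^2,\qquad ZC^\eta\le X\ll N\Lambda^{1/2}.\tag{4.3}$$

Insert (2.2). We take the lower sign, since the upper one changes only signs in what follows. Then $I=KGX^{-1/2}J$, where

$$J=\iint V_1\,e^{i\varphi}\,dy_1dy_2,\qquad\varphi=t\log(y_2/y_1)+\xi_1y_1+\xi_2y_2-\omega(x),$$

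$$\xi_1=\frac{2\pi Na}{cq},\qquad\xi_2=\frac{2\pi Nb}{cq},\qquad x=\frac{4\pi N\sqrt{\ell y_1y_2}}c.$$

The amplitude $V_1$ is flat in $y_1,y_2,c,\ell$ and supported in $1\le y_i\le2$. It remains to show that

$$\mathcal S:=\sum_\ell\sum_c\ \sum_{c\mid ab-q^2\ell}\frac{Nw(\ell)}{qcDX^{1/2}}\,\Xi\,J\ll C^\varepsilon.\tag{4.4}$$

The fraction in (4.4) is $O(C^\varepsilon X^{1/2}/q\Lambda)$. With $z=ab/(q^2\ell)$, we record that

$$y_1\frac{\partial\varphi}{\partial y_1}=\xi_1y_1-t-\frac\Omega2,\qquad y_2\frac{\partial\varphi}{\partial y_2}=\xi_2y_2+t-\frac\Omega2,\qquad4\xi_1\xi_2y_1y_2=zx^2.\tag{4.5}$$

In Sections 5 and 6 we shall show that, apart from admissible terms,

$$\mathcal S\ll C^\varepsilon\frac{X^{1/2}}{C\Lambda}\sup|\mathcal B|.\tag{4.6}$$

Here $\mathcal B$ runs over sums of type (I) or (II) in Lemma 6, with the present $C$ and with

$$M\asymp C^2\Lambda X^{-2},\qquad|Q|/M\ll(X/Z)^2/\Lambda.\tag{4.7}$$

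Let us check that this suffices. Put $H=(C\Lambda X^{-3/2})^3$. The trivial bound for the right side of (4.6) is $C^\varepsilon H^{1/3}$. We may therefore assume $H\ge1$, and then Lemma 6 gives (4.4) as soon as (3.4) holds.

From (4.1), (4.3) and $C^{2/3}\le Z\le C^{7/9}$ we obtain

$$C^7\Lambda^7\le Z^{11},\quad C^3\Lambda^4\le Z^5,\quad C^4\Lambda^6\le Z^7,\quad C^7\Lambda^5\le Z^{21/2},\quad C^3\Lambda^2\le Z^{9/2}.$$

By (4.7), $U\asymp X^3C^{-2}\Lambda^{-3}$ and $\theta\ll(X/Z)^2H/\Lambda$. Hence

$$\frac{UH^6}M\asymp\Big(\frac{C^7\Lambda^7}{X^{11}}\Big)^2,\qquad\frac{H^2}{UM}\asymp\Big(\frac{C^3\Lambda^4}{X^5}\Big)^2,\qquad\frac{H^2\Lambda}M\asymp\frac{C^4\Lambda^6}{X^7},$$

$$\theta UH^2\ll\frac{C^7\Lambda^5}{Z^2X^{17/2}},\qquad\theta\ll\frac{C^3\Lambda^2}{Z^2X^{5/2}}.$$

Since $X\ge ZC^\eta$, all five quantities are $O(C^{-\eta})$. This proves (3.4).

## 5. The critical line

Here $q=1$, $C=t$ and $\Xi=1$. By (4.5), a critical point of $\varphi$ satisfies $zx^2=\Omega^2-4t^2$, that is,

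$$(1-z)x^2=4(t^2-\sigma K^2).\tag{5.1}$$

The right side is $\asymp t^2$.

Suppose first that $X\le t^{1-\eta}$. Integration by parts shows that $J$ is negligible unless $\xi_1\asymp t$ and $-\xi_2\asymp t$. So $m=-ab$ is positive and of the size $M$ in (4.7). The Hessian of $\varphi/t$ is $\operatorname{diag}(y_1^{-2},-y_2^{-2})+O(t^{-\eta})$, and the critical point is determined by (5.1) and (4.5). In the variables $Y_i=|\xi_i|y_i$,

$$\varphi=t\log|a/b|+t\log(Y_2/Y_1)+Y_1-Y_2-\omega\big(2\sqrt{Y_1Y_2\ell/m}\big).$$

Stationary phase therefore gives, up to a negligible error,

$$J=t^{-1}|a/b|^{it}\,e(\phi(\ell,m))\,V_2(a,b,c,\ell)$$

with $V_2$ flat. The derivative of the critical value in $m$ is $\Omega/2m$, so (5.1) yields

$$2\pi\,\partial_m\phi=\frac1m\sqrt{\frac{t^2\ell+\sigma K^2m}{m+\ell}}=\frac{t\ell^{1/2}}{m^{3/2}}\Big(1+\frac{\sigma K^2m}{t^2\ell}\Big)^{1/2}\Big(1+\frac\ell m\Big)^{-1/2}.$$

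We have $K^2m/(t^2\ell)\asymp(K/X)^2$ and $\ell/m\asymp(X/t)^2$. Both are $O(t^{-2\eta})$, so $\phi$ is of type (I).

Separate the variables in $V_2$ by Mellin inversion, at a cost of $t^\varepsilon$. The sum over $ab=-m$ then becomes a coefficient $\beta_m$, and the sum over $c\mid m+\ell$ becomes a coefficient $\gamma_{m+\ell}$. Both are $O(t^\varepsilon)$. This proves (4.6) and (4.7) in the present range.

Now suppose that $X>t^{1-\eta}$. Here a crude estimate is enough. The integral $J$ is negligible unless $\xi_i\ll Xt^\eta$. Hence $a,b,c\ll\Lambda^{1/2}t^{2\eta}$, and for each $\ell$ there are $O(\Lambda t^{O(\eta)})$ triples with $c\mid ab-\ell$.

All derivatives of $\varphi$ are $O(Xt^\eta)$. Use a smooth partition into squares of side $X^{-1/2}t^{-\eta/2}$ and integrate by parts. Up to a negligible error, $|J|$ is at most $t^\varepsilon$ times the measure of the set where $\nabla\varphi\ll X^{1/2}t^\eta$.

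On this set (5.1) holds with an error $O(X^{3/2}t^{2\eta})$. The error is $o(t^2)$, because $X\ll t^{10/9+\eta}$. Thus $x/X$ lies in an interval of length $O(X^{3/2}t^{2\eta-2})$. Adding the first two formulas in (4.5) shows that some $|\xi_i|$ is $\gg X$. For fixed $x$, the corresponding $y_i$ then lies in an interval of length $O(X^{-1/2}t^\eta)$. So $J\ll Xt^{-2+O(\eta)}$. Since $\Lambda\le t^{2/9}$ and $X\ll t^{1+\eta}\Lambda^{1/2}$,

$$\mathcal S\ll\frac{X^{1/2}}\Lambda\cdot\Lambda^2\cdot Xt^{-2+O(\eta)}\ll\Lambda^{7/4}t^{-1/2+O(\eta)}\ll t^{-1/9+O(\eta)}.$$

This completes the proof of Theorem 1.

## 6. The central point

Here $t=0$ and $C=qK$. By (4.5), $J$ is negligible unless $\xi_1$ and $\xi_2$ are positive and $\asymp X$. Substitute

$$\xi_1y_1=\tfrac12\sqrt z\,xe^v,\qquad\xi_2y_2=\tfrac12\sqrt z\,xe^{-v}.$$

Then $dy_1dy_2=2y_1y_2\,dv\,dx/x$ and $\varphi=\sqrt z\,x\cosh v-\omega(x)$. Stationary phase in $v$ produces a factor $X^{-1/2}$ and leaves the phase $\sqrt z\,x-\omega(x)$, whose derivative is

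$$\sqrt z-\sqrt{1+4\sigma K^2/x^2}.$$

In the variable $x/X$, the second derivative of this phase has size $K^2/X$, and the higher ones are $O(K^2/X)$. By (4.3) and $C\le K^{3/2}$, we have $K^2/X\ge K^{1/4}$. The integral is therefore negligible unless $\sigma(z-1)$ is positive and $\asymp K^2/X^2$.

Put

$$m=\sigma(ab-q^2\ell),\qquad Q=\sigma q^2,\qquad\text{so that}\quad m+Q\ell=\sigma ab.$$

Then $m\asymp M\asymp q^2\Lambda K^2/X^2$. This gives (4.7), and also $M\ll|Q|\Lambda C^{-2\eta}$. The critical point is $x=2K|z-1|^{-1/2}$. A second application of stationary phase gives, up to a negligible error,

$$J=K^{-1}e(\phi(\ell,m))\,V_3(a,b,c,\ell,m).$$

Here $V_3$ is flat in five independent variables, once we write $z=1+m/(Q\ell)$ in the phase.

The derivative of the critical value in $z$ is $x/(2\sqrt z)=K(z|z-1|)^{-1/2}$. Hence

$$2\pi\,\partial_m\phi=\sigma K|m(m+Q\ell)|^{-1/2}=\sigma C\,|Qm(m+Q\ell)|^{-1/2},$$

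and $\phi$ is of type (II).

Consider the terms with $q\nmid c$, and separate the variables in $V_3$. The sum over $c\mid m$ becomes a coefficient $\beta_m$. The sum over $ab=|m+Q\ell|$, which carries the factor $\bar\chi(a)\chi(-b)$, becomes a coefficient $\gamma_{m+Q\ell}$. Both are $O(C^\varepsilon)$, and (4.6) follows.

In the terms with $q\mid c$, Lemma 2 gives $q^2\mid m$ and $|\Xi|\le q$. Estimated trivially, they contribute

$$\ll C^\varepsilon\frac{X^{1/2}}{C\Lambda}\cdot\frac{\Lambda M}q\asymp C^\varepsilon K\Lambda X^{-3/2}\ll C^\varepsilon,$$

since $\Lambda\le K^{1/3}$ and $X\ge K$. This completes the proof of Theorem 2, and hence of Theorem 3.

## 7. Discussion

The following remarks explain the limits of the argument and are not used above.

Suppose that $K\ge C^{2/3}$, that the spectral interval has about unit length, and that the amplifier is just long enough for the diagonal to give the Weyl bound. Then $\Lambda=K^2C^{-4/3}$ and $M=C^{2/3}$, and one has to save $\Lambda^{1/4}$ in (1.6). The diagonal terms of $\operatorname{tr}(TT^*)^2$ allow at most this saving, so that trace cannot pass the exponent $\frac13$. The cubic trace makes the same saving already with blocks of length $H=\Lambda^{3/4}$, which leaves room to go further.

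The price is that the sums over $m$ must save $H^2$ on average. Square-root cancellation saves $M^{1/2}$, so we need $\Lambda^3<M$, that is, $K<C^{7/9}$. This is the source of the numbers $\frac97$ and $\frac27$. Any further power saving from the sum over the sextuples should widen both ranges.

At the untwisted central point, $\Lambda$ and $M$ have the same size. The full matrix is then a single block, and the multiplicity of large singular values on which Lemma 6 relies is lost. It seems that one would have to use the divisor functions hidden in $\beta$ and $\gamma$, which we have treated as arbitrary.

Regularity enters only through Lemma 3. Theorems 1 and 2 therefore hold for any family of forms in which $\sum_{l\le D}|\lambda_f(l)|\gg DK^{-\varepsilon}$ for the length $D$ of (4.1). The usual substitute, based on $\lambda(p)^2-\lambda(p^2)=1$, may force the amplifier onto the squares, and this costs more than Lemma 6 gains.
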